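\documentclass[12pt]{article}
\usepackage{amssymb,latexsym,amsmath}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\qed}{\mbox{}\nolinebreak\hfill$\Box$\par\smallskip}
\newenvironment{proof}{\par\noindent{\it Proof.} }{\qed}
\newenvironment{prclaim}{\par\noindent{\it Proof of the Claim.} }{\qed}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Ver}{Ver}
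\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\td}{trdeg}

\title{On function field Zilber-Pink:\\
the semiabelian case in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a subvariety of an arbitrary semiabelian variety in characteristic $p$. Suppose that $X$ has a dense set of points lying in translates, by elements of a group of finite rank, of algebraic subgroups of dimension at most $d$. We prove that $X$ has codimension at most $d\dim X$ in a special subvariety of the form $X+N$, and codimension at most $d$ if the points are separable. Function field Mordell-Lang is the case $d=0$. Without separability the bound $d$ is false: the bound $d\dim X$ is optimal for surfaces and has the right order of growth. We also determine exactly which semiabelian varieties satisfy the uncorrected Zilber-Pink statement.
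\end{abstract}

\noindent 2020 Mathematics Subject Classification 11G10, 14L05 (primary), 03C98, 14G17 (secondary).

\section{Introduction}

In \cite{BBP}, Benoist, Bouscaren and Pillay use a socle theorem to reduce function field Mordell-Lang for semiabelian varieties, a theorem of Hrushovski \cite{H}, to the case of traceless abelian varieties. Characteristic $p$ is their main concern and will be our only one. There the theorem describes the subvarieties with a dense set of points in the prime-to-$p$ division hull of a finitely generated group. We replace this hull by a much larger set: the sum of any group of finite rank and of all algebraic subgroups up to a given dimension. This is the setting of the Zilber-Pink conjecture.

Throughout, $K$ is algebraically closed of characteristic $p$, $k=\Fp^{alg}$, and $G$ is a semiabelian variety over $K$. Subvarieties are closed and irreducible, and sums and images of subvarieties are replaced by their Zariski closures. We call $G$ {\em isotrivial} if it is isogenous to a semiabelian variety over $k$. A subvariety of $G$ is {\em special} if it is the preimage of a translate of $\psi(Z_0)\subset G/N$, where $N$ is a semiabelian subvariety, $\psi:S_0\to G/N$ is a homomorphism, and the semiabelian variety $S_0$ and its subvariety $Z_0$ are defined over $k$. Put
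$$\delta(X)=\min\{\dim(X+N)-\dim X:\ N\subset G \mbox{ semiabelian},\ X+N\mbox{ special}\}.$$
Thus $\delta(X)=0$ exactly when $X$ is special. Let $G_{[d]}$ be the union of the semiabelian subvarieties of dimension at most $d$. A group $\Gamma$ has {\em finite rank} if $\dim_\Q\Gamma\otimes\Q<\infty$.

\begin{theorem}\label{main}
Let $\Gamma\subset G(K)$ have finite rank, let $X$ be a subvariety of $G$, and suppose that a set $\Xi\subset X\cap(\Gamma+G_{[d]})$ is Zariski dense in $X$.

(a) We have $\delta(X)\le d\dim X$.

(b) If $G$ is defined over a finitely generated extension $F$ of $k$ and $\Xi\subset G(F^{sep})$, then $\delta(X)\le d$.
\end{theorem}

For a subvariety $Y$, let $\langle Y\rangle$ be the smallest algebraic subgroup containing $Y$, and call $\dim\langle Y\rangle-\dim Y$ its {\em defect}. It is {\em optimal} in $X$ if every strictly larger subvariety of $X$ has larger defect. We say that {\em Zilber-Pink holds for $G$} if each subvariety of $G$ has finitely many optimal subvarieties.

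\begin{theorem}\label{ZP}
Zilber-Pink holds for $G$ if and only if $G$ has no isotrivial subquotient of dimension at least $2$.
\end{theorem}

These results go beyond \cite{BBP} in the following ways.

(i) For $d=0$ and $X$ with finite stabilizer, Theorem \ref{main} says that $X$ is a translate of $\psi(Z_0)$. This contains the characteristic $p$ cases of the Mordell-Lang statement and of the algebraic socle theorem of \cite[Section 4]{BBP}, over any field of constants, and it allows $p$-power division points. Our main interest is in $d>0$, for groups which need be neither isotrivial nor split.

(ii) One would hope for $\delta(X)\le d$ with no separability hypothesis. We disprove this. For each even $n\ge2$ and each $d\ge1$ there is an example with $\dim X=n$ and $\delta(X)=d(n/2+1)$. So (a) is optimal for surfaces, and at most a factor $2$ can be gained in general. We do not know the exact constant when $\dim X\ge3$. The bound in (b) is optimal.

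(iii) Theorem \ref{ZP} covers, for instance, every extension by $\Gm$ of an abelian variety without isotrivial factor, with no restriction on the points.

\smallskip
The case $d=0$ is the conjecture of Abramovich and Voloch \cite{AV}. Ghioca and Moosa \cite{GM} proved it for isotrivial $G$, and R\"ossler \cite{Ro} and Ambrosi \cite{Am} for certain abelian varieties. For the function field aspects of Zilber-Pink in characteristic $0$, see \cite{CGMM,BD,ZPC}. In characteristic $p$, Masser \cite{Ma} stated a conjecture for curves in tori and proved it in $\Gm^3$, and Kowalski \cite{Ko} obtained versions of the theorem of Ax \cite{Ax} on formal subgroups. The recent preprint \cite{GF} studies Ax-Schanuel in characteristic $p$, together with Masser's conjecture and a Zilber-Pink statement for products. None of these Mordell-Lang or Zilber-Pink results is used in our proofs, and neither are Zariski geometries.

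Section 2 contains preliminaries. Section 3 proves an inequality of Ax type for non-constant groups, which plays the role of the socle theorem. Section 4 treats the points which this inequality does not see. Section 5 proves the two theorems, and Section 6 gives the examples. The appendix contains a theorem of the kernel, needed only for Theorem \ref{ZP}, which rests on D'Addezio's parabolicity theorem \cite{DA}.

Several ideas are borrowed. Showing that tangent spaces are defined over the constants goes back to \cite{AV} and \cite{PZ}. The system of tangent spaces in Section 3 is modelled on the Frobenius flocks of \cite{BDP}. Splitting the slope filtration by repeated division by $p$ is inspired by P.~Ziegler's proof of Mordell-Lang \cite{Zi}. The appendix follows \cite{Am} in using the isocrystal of a $1$-motive.

\section{Preliminaries}

\subsection{Semiabelian varieties and $p$-divisible groups}

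A {\em formal group} means a connected $p$-divisible group, and $\wh G$ is the formal group of $G$. A {\em quasi-homomorphism} is an element of $\Hom\otimes\Q$. We write $\Fr$ and $\Ver$ for Frobenius and Verschiebung, and normalize slopes so that $\wh\Gm$ has slope $1$.

\begin{fact}\label{rigid}
Let $M$ be separably closed and let $\cG$ be a $p$-divisible group over $M$.

(i) Semiabelian subvarieties of, and homomorphisms between, semiabelian varieties over $M$ are defined over $M$.

(ii) $\cG$ has a slope filtration, in which the highest slope part is a subgroup. An isoclinic group of slope $\lambda$ over $M$ is isogenous to a group over $\Fp$ on which $\Fr^a=p^b$, with $b/a=\lambda$. Over $M^{alg}$ the isogeny category is semisimple.

(iii) If $M'/M$ is regular, every $p$-divisible subgroup of $\cG_{M'}$ is defined over $M$.
\end{fact}

Part (i) follows from the density of prime-to-$p$ torsion. For (ii) see \cite[Corollary 13]{Zink}, \cite[Proposition 3.1]{OZ} and the Dieudonn\'e-Manin theorem. By the latter, a subgroup as in (iii) is geometrically the image of an endomorphism, and endomorphisms are defined over $M^{alg}$. This gives (iii).

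We will use the following {\em specialization principle}. If $M_1$ and $M_2$ are linearly disjoint over $k$, a formula of algebraically closed fields with parameters in $M_1$ which is satisfied by a tuple from $M_2$ is satisfied by a tuple from $k$. Indeed, $k$-points are dense in any $k$-variety. In particular, isogenous semiabelian varieties defined over $M_1$ and over $M_2$ are isotrivial.

The subgroup {\em generated} by a subvariety $Y$ is the smallest semiabelian subvariety of which a translate contains $Y$.

\begin{lemma}\label{generate}
Let $Y\subset G$ generate $G^1$, and let $y$ be a generic point of $Y$. A homomorphism $f:\wh G\to P$ which vanishes on the formal germ of $Y-y$ at $0$ vanishes on $\wh{G^1}$.
\end{lemma}
\begin{proof}
For large $l$ the sum map from $Y^l$ to a coset of $G^1$ is dominant. At a generic point it is flat, hence injective on completed local rings.
\end{proof}

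\begin{lemma}\label{delta}
(i) $\delta$ is invariant under isogenies.

(ii) If $\bar X$ is the image of $X$ in $G/N$, then $\delta(X)\le\dim(X+N)-\dim X+\delta(\bar X)$.

(iii) If $Z_0\subset S_0$ are defined over $k$ and $\psi:S_0\to G$ is a homomorphism, then $\delta(X+\psi(Z_0))\le\delta(X)$.
\end{lemma}
\begin{proof}
Images of special subvarieties are special. If $nZ$ is special, so is $Z$: replace $Z_0$ by a component of $[n]^{-1}Z_0$, and note that the components of $[n]^{-1}(nZ)$ are translates of each other. This gives (i). Part (ii) follows by taking preimages. For (iii), if $X+N$ is special then so is $X+\psi(Z_0)+N$. Moreover the generic fibre of $X+\psi(Z_0)$ over its image in $G/N$ contains a translate of the generic fibre of $X$.
\end{proof}

\subsection{The fields}

Let $F$ be finitely generated over $k$, put $F_s=F^{sep}$, and suppose that $K=F^{alg}$. Given an ultrafilter $\cU$ on a set $I$, let ${}^*K$ and $L$ be the ultrapowers of $K$ and $F_s$. Put
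$$C=\bigcap_nL^{p^n},\qquad E=(FC)^{sep}\subset L.$$
The field $C$ is algebraically closed. A separating transcendence basis $t$ of $F/k$ is a $p$-basis of $L$. Hence $C$ and $K$ are linearly disjoint over $k$, $t$ is a $p$-basis of $E$, and the extensions $L/E$ and $E/F_s$ are regular.

For $m\in{}^*\mathbb N$, the map $\sigma:a\mapsto a^{p^m}$ is an automorphism of ${}^*K$ preserving $k$. If $m$ is infinite we call $\sigma$ an {\em infinite Frobenius}; then $K^\sigma\subset C$. It follows that $K^\sigma$ and $K^{\sigma'}$ are linearly disjoint over $k$ whenever $m-m'$ is infinite.

\subsection{Kummer classes}

Let $G$ be defined over a separably closed field $M$, let $H\subset G[p^\infty]$ be a $p$-divisible subgroup, and let $P=G[p^\infty]/H$. Multiplication by $p^n$ induces an isogeny
$$\rho_n:G/H[p^n]\longrightarrow G$$
with kernel $P[p^n]$. For $y\in G(M)$ let $\kappa_n(y)$ be the class of $\rho_n^{-1}(y)$ in the flat cohomology group $H^1(M,P[p^n])$. As $G/H[p^n]$ is smooth, $\kappa_n$ identifies this group with the cokernel of $\rho_n$ on $M$-points. A nonzero class stays nonzero over regular extensions of $M$. The projection $f:\wh G\to P$ induces a homomorphism $f_n$ on the formal group of $G/H[p^n]$, and
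\begin{equation}\label{fn}
f\rho_n=p^nf_n.
\end{equation}

\begin{definition}
A group {\em of mixed type} is a product $G=G'\times G''$ of semiabelian varieties, with $G'$ over $F_s$ and $G''$ over $C$, together with a descent of $G''[p^\infty]$ to $k$. Then $G[p^\infty]$, and so any $H$ and $P$ as above, are defined over $F_s$. A point $y\in G(L)$ is {\em standard modulo $H$} if $\kappa_n(y)\in H^1(F_s,P[p^n])$ for all $n$.
\end{definition}

Note that $H^1(L,P[p^n])$ is the ultrapower of $H^1(F_s,P[p^n])$, since torsors are finite schemes of fixed degree. Being standard passes to quotients by product subgroups, with $H$ replaced by its image. It is unaffected by adding a point of the divisible group $G''(C)$.

\begin{lemma}\label{restrict}
Suppose that $y$ is standard modulo $H$ and lies in a semiabelian subvariety $S=S'\times S''$. Let $H_S$ be the largest $p$-divisible subgroup of $H\cap S[p^\infty]$. Then some $p^ly$ is standard modulo $H_S$ in $S$.
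\end{lemma}
\begin{proof}
Let $P_1$ be the image of $S[p^\infty]$ in $P$. The map $H^1(F_s,P_1[p^n])\to H^1(F_s,P[p^n])$ has finite kernel, so the class of $y$ with values in $P_1[p^n]$ comes from $F_s$. Finally, some $p^l$ factors through the isogeny $S[p^\infty]/H_S\to P_1$.
\end{proof}

\section{A socle theorem for formal groups}

\subsection{Tangent spaces}

Let $G$ be a semiabelian variety over an algebraically closed field $\Omega$. Let $y$ be a point of $G$ in an algebraically closed extension $\Omega'$, whose locus $Y$ over $\Omega$ generates $G$. Lie algebras are extended to $\Omega'$.

A {\em model} is a semiabelian variety $G'$ over $\Omega$ with a quasi-isogeny from $G$. Every formal group quasi-isogenous to $\wh G$ is the formal group of a model. The group $G(\Omega')/G(\Omega)$ is uniquely divisible, so $y$ has an image $y'$ in $G'$, with locus $Y'$, well defined up to translation by $G'(\Omega)$. Let $T(G')\subset\Lie G'$ be the tangent space of $Y'$ at $y'$.

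Say that $G''$ {\em dominates} $G'$ if the induced quasi-isogeny $\wh{G''}\to\wh{G'}$ is a homomorphism. It then comes from an isogeny defined on an \'etale cover of $G''$, so it maps $T(G'')$ into $T(G')$.

Let $f$ be a surjective quasi-homomorphism from $\wh G$ to a formal group $P$ over $\Omega$. A model $G'$ is {\em adapted} if $f$ induces a homomorphism $\wh{G'}\to P$. Define
$$\tau(f)=\sum_{G'\ {\rm adapted}}df(T(G'))\subset\Lie P.$$
Fix an adapted $G'$, and let $\Phi_m$ be the kernel of $\Fr^m$ on $\ker(f:\wh{G'}\to P)$. Any adapted $G''$ dominates $G'/\Phi_m$ for large $m$. Indeed, if $p^b$ times the quasi-isogeny $\wh{G''}\to\wh{G'}$ is a homomorphism, that homomorphism sends $\wh{G''}[p^b]$ into $\ker f$, hence into some $\Phi_m$. Therefore
\begin{equation}\label{cofinal}
\tau(f)=df(T(G'/\Phi_m))\quad\mbox{for large }m.
\end{equation}
In particular $\dim\tau(f)\le\dim Y$.

\begin{lemma}\label{tau}
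(i) If $u:P\to P'$ is a surjective homomorphism, then $du(\tau(f))\subset\tau(uf)$. Also $\tau(\Fr\circ f)=\tau(f)^{(p)}$.

(ii) Choose $G'$ with $\wh{G'}=W\times P$ and $f$ the projection, and put $G'_m=G'/W[\Fr^m]$. For large $m$ we have $T(G'_m)=T_m\oplus\tau(f)$, with $T_m\subset\Lie W^{(p^m)}$.

(iii) If $u$ is a quasi-isogeny, then $\dim\tau(uf)=\dim\tau(f)$.

(iv) If $P\neq0$, then $\tau(f)\neq0$.
\end{lemma}
\begin{proof}
Part (i) follows from the definition, since every model is the Frobenius twist of a model. Part (ii) follows from (\ref{cofinal}), because $G'_m\to G'_{m+1}$ has differential $(0,{\rm id})$.

Let $Y'_m\subset G'_m$ be the loci. The map $Y'_m\to Y'_{m+1}$ is purely inseparable of height at most one. So its degree is $p^e$, where $e$ is the dimension of the kernel of its differential. For large $m$, $e=\dim Y-\dim\tau(f)$. If $u$ is an isogeny, dividing all the $G'_m$ by $\ker u$ changes $\deg(Y'\to Y'_m)$ by a bounded factor. This proves (iii).

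If $\tau(f)=0$, then $e=\dim Y$ for all $m$, so $\Omega(Y'_m)=\Omega(Y')^{p^m}$. The map from the germ of $Y'$ to $P$ factors through the germ of each $Y'_m$, so it vanishes to every order. By Lemma \ref{generate}, $P=0$.
\end{proof}

\begin{lemma}\label{separate}
Let $f=(f_1,f_2)$ have target $P_1\times P_2$, and suppose that $\tau(f_2)=\Lie P_2$. There is an integer $a$ with the following property. Let $u_i:P_i\to P'_i$ be quasi-isogenies such that, for some $j\in\Z$, both $p^{-a}\Fr^ju_1$ and $(\Fr^ju_2)^{-1}$ are isogenies. Then $\tau(u_1f_1,u_2f_2)\supset\Lie P_2'$.
\end{lemma}
\begin{proof}
By Lemma \ref{tau}(i) we may take $j=0$. Start from a model with formal group $W\times P_1\times P_2$, on which $f$ is the projection, and divide it by $(W\times P_1)[p^{a-1}]$. By (\ref{cofinal}) for $f_2$, if $a$ is large we obtain a model $G'$ in which the germ of $Y'$ is formally smooth over $P_2$.

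Let $G''\to G'$ be the purely inseparable isogeny given by $1\times1\times u_2^{-1}$. By base change, the germ of the preimage of $Y'$ is formally smooth over $P'_2$. It is therefore the germ of $Y''$, and $T(G'')$ maps onto $\Lie P_2'$. On $G''$, the map $u_1f_1$ is $p$ times a homomorphism, so its differential vanishes.
\end{proof}

\subsection{The inequality}

\begin{theorem}\label{socle}
Let $G$ be a semiabelian variety over $E$, let $H\subset G[p^\infty]$ be a $p$-divisible subgroup, and let $y\in G(L)$ be such that every $\kappa_n(y)$ comes from $E$. Let $G^1$ be generated by the locus of $y$ over $E$, and let $\bar H$ be the image of $H$ in $G/G^1$. Then
$$\dim G^1+\dim\bar H\le\dim H+\td(y/E).$$
\end{theorem}
\begin{proof}
Let $Q$ be the image of $\wh{G^1}$ in $P=G[p^\infty]/H$, and $f:\wh{G^1}\to Q$ the projection. Then $\dim Q=\dim G^1+\dim\bar H-\dim H$. The locus over $E$ of an $L$-point is geometrically integral, so it has an $E$-point. After translation we may thus apply the previous subsection to $G^1$, with $\Omega=E^{alg}$. It suffices to prove that $\tau(f)=\Lie Q$. We first show:
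\begin{equation}\label{rational}
\mbox{$\tau(uf)$ is defined over $L$ for each surjective quasi-homomorphism $u$ over $E$.}
\end{equation}
Choose $n$ such that $p^nu$ is a homomorphism. By hypothesis $y\in\rho_n(y_n)+G(E)$ for some $L$-point $y_n$. The subgroup generated by the locus of $y_n$ is a model defined over $E$, and it is adapted to $uf$ by (\ref{fn}). Its quotients by the $\Phi_m$ are defined over $E$, and the image of $y$ in each of them can be taken $L$-rational. So (\ref{rational}) follows from (\ref{cofinal}).

Suppose that $\tau(f)\ne\Lie Q$. Replace $Q$ by a quotient over $E$ of least dimension with this property. By Lemma \ref{tau}(iii), we remain free to change $Q$ by an $E$-isogeny.

\begin{claim}\label{constant}
If $Q_1\ne0$ is a formal subgroup of $Q$ over $E$ which is $E$-isogenous to a group over $C$, then $\dim\tau(f)=\dim Q-\dim Q_1$.
\end{claim}
\begin{prclaim}
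After a pushout, $Q_1$ is defined over $C$. Let $\pi:Q\to Q_2=Q/Q_1$ be the projection. Let $r:Q\to Q_1$ be a quasi-homomorphism over $\Omega$ which is the identity on $Q_1$. For a quasi-isogeny $u:Q_1\to P_1$ over $C$, put
$$f_{u,n}=(urf,\ p^{-n}\pi f).$$
By minimality of $Q$ and Lemma \ref{separate}, for large $n$ we have
\begin{equation}\label{theta}
\tau(f_{u,n})=\theta(u)\oplus\Lie Q_2,\qquad \theta(u)\subset\Lie P_1.
\end{equation}
By Lemma \ref{tau}(iii), $\dim\theta(u)=\dim\tau(f)-\dim Q_2$. Lemma \ref{tau}(i), applied to $1\times p$, shows that $\theta(u)$ does not depend on $n$. Applied to $\Fr$ and then to $1\times\Ver$, it shows that $\theta(\Fr\circ u)=\theta(u)^{(p)}$.

For large $n$, $p^nur$ is a homomorphism. The pushout of $Q$ along $p^nu$ is then an $E$-form of $P_1\times Q_2$ containing $P_1$, and $(ur,p^{-n}\pi)$ is $p^{-n}$ times the canonical map to it. By (\ref{rational}), $\theta(u)$ is defined over $L$. Hence $\theta(u)=\theta(\Fr^{-j}u)^{(p^j)}$ is defined over $L^{p^j}$ for all $j$, that is, over $C$.

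Suppose that the spaces $\theta(u)$ are nonzero. Fix $n$ such that (\ref{theta}) holds for $u={\rm id}$. It then holds for every isogeny $u$. Let $Y'_m\subset G'_m$ be as in Lemma \ref{tau}(ii) for $f_{{\rm id},n}$. For an isogeny $u$ and large $m$, the $C$-rational vectors of $\theta(u)$ are invariant vector fields tangent to the image of $Y'_m$ in $G'_m/\ker u$. They generate the Lie algebra of a nonzero height one subgroup of $P_1$, defined over $C$, which stabilizes that image.

Starting from $u={\rm id}$, divide repeatedly by these subgroups. We get a strictly increasing sequence of finite subgroups $\Psi_i\subset Q_1$ over $C$, each of which stabilizes $Y'_m$ for all large $m$. By Dieudonn\'e theory their union contains a nonzero $p$-divisible subgroup $S$.

Now let $u$ be the quotient by $S[\Fr^j]$. Since $S[\Fr^{j+1}]$ stabilizes $Y'_m$ for large $m$, the space $\tau(f_{u,n})$ contains $\Lie(S/S[\Fr^j])$. By minimality of $Q$, some model adapted to the quotient $(Q_1/S)\times Q_2$ has tangent space mapping onto the Lie algebra of that quotient. For large $j$ this model is adapted to $f_{u,n}$, by the argument preceding (\ref{cofinal}). Thus $\tau(f_{u,n})$ is the whole Lie algebra, a contradiction. So $\theta(u)=0$.
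\end{prclaim}

Apply the Claim to the highest slope part $Q_1$ of $Q$. After a pushout, $Q_1$ has a complement $Q_2$ over $\Omega$. By Lemma \ref{tau}(iv), $Q_2\neq0$. All slopes of $Q_2$ are smaller than that of $Q_1$. So, given $a$, for large $n$ there is $j$ such that $p^{-a-n}\Fr^j$ is an isogeny on $Q_1$ and $p^{-n}\Fr^j$ is the inverse of an isogeny on $Q_2$. By Lemma \ref{separate} and the Claim,
$$\tau(p^{-n}f)=\Lie Q_2.$$
By (\ref{rational}) this space is defined over $L\cap\Omega=E$, and hence so is $Q_2[\Fr]$. Repeating the argument with $Q/Q_2[\Fr]$, and so on, shows that $Q_2$ is an $E$-subgroup of $Q$. But then the Claim also applies to the product of $Q_1$ with the highest slope part of $Q_2$. This gives a different value for $\dim\tau(f)$, a contradiction.
\end{proof}

\section{Descent to the constants}

Theorem \ref{socle} leaves us with the image of $y$ in $G/G^1$, which is $E$-rational. We study such points through their Taylor expansions.

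\subsection{Arcs}

Let $F_1,F_2$ be algebraically closed and linearly disjoint over $k$, and let $\Omega=(F_1F_2)^{alg}$. Choose a transcendence basis $(c_\alpha)$ of $F_2/k$ and variables $\eta_\alpha$. For a field $M$, let $\cR_M$ be the union of the rings $M[[\eta_{\alpha_1}^{1/p^m},\dots,\eta_{\alpha_l}^{1/p^m}]]$. By Hensel's lemma and perfectness, there is a unique $F_1$-homomorphism $\iota:\Omega\to\cR_\Omega$ which sends $c_\alpha$ to $c_\alpha+\eta_\alpha$ and is the identity at $\eta=0$.

For $G$ over $F_1$, the {\em arc} of $y\in G(\Omega)$ is $\iota(y)-y\in\wh G(\cR_\Omega)$. If $Y$ is the locus of $y$ over $F_1$, the arc maps to the germ of $Y-y$. By generic flatness this map is {\em dominant}, meaning injective on functions. So Lemma \ref{generate} applies to homomorphisms which kill the arc.

\begin{definition}
The point $y$ {\em descends modulo} a semiabelian subvariety $N$ if its image in $G/N$ lies in $\psi(z)+(G/N)(F_1)$, for some semiabelian variety $S_0$ over $k$, some $z\in S_0(F_2)$ and some homomorphism $\psi:S_0\to G/N$ over $F_1$.
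\end{definition}

\begin{lemma}\label{arc}
Let $P$ be a formal group over $k$ and $f:\wh G\to P$ a homomorphism over $F_1$. If $f(\iota(y)-y)$ has coefficients in $F_2$, then $y$ descends modulo some $N$ with $f(\wh N)=0$.
\end{lemma}
\begin{proof}
Take a copy $F_1'$ of $F_1$, linearly disjoint from $\Omega$ over $k$, and let $(G',f',y')$ be the corresponding conjugate over $F_2$. Let $J\subset G\times G'$ be generated by the locus of $(y,y')$ over $M=(F_1F_1')^{alg}$. Since $f-f'$ kills the arc of $(y,y')$, it kills $\wh J$.

Let $N$ be the reduced identity component of $J\cap(G\times0)$, and let $J'$ be the image of $J$ in $G'$. Then $f(\wh N)=0$, and $J/N\to J'$ is an isogeny. A multiple of its inverse gives a homomorphism $\psi:J'\to G/N$ over $M$ with
$$y\bmod N=\psi(z)+b,\qquad z\in J'((F_1'F_2)^{alg}),\quad b\in(G/N)(M).$$
Here $N$ is defined over $F_1$ and $J'$ over $F_1'$. Choose a finite tuple $s$ from $F_1'$ defining $J'$, such that $\psi$ and $b$ are algebraic over $F_1(s)$ and $z$ is algebraic over $F_2(s)$. The existence of such data, with given polynomials witnessing the algebraicity, is a formula in $s$ over $\Omega$. Specialize $s$ to $k$.
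\end{proof}

\subsection{Standard points}

We consider two kinds of groups of mixed type:

(I) $G$ is defined over $F_s$, and $(F_1,F_2)=(K,C)$;

(II) $G$ is defined over $C$, $G[p^\infty]$ over $k$, and $(F_1,F_2)=(C,K)$.

\begin{proposition}\label{descent}
In either case, if $y\in G(E)$ is standard modulo $H$, then $y$ descends modulo some $N$ with $\wh N\subset H$.
\end{proposition}
\begin{proof}
{\em Case (II).} Take $t$ as the transcendence basis, so that $\iota(E)\subset E[[\eta]]$. Let $\varphi$ be the image of the arc of $y$ in $P^0$, which is defined over $k$. Take a copy $C'$ of $C$, linearly disjoint from $KC$ over $k$, and let $G',y',\varphi'$ be the conjugates over $K$.

As $y$ is standard, $y$ and $y'$ have the same Kummer classes. So $(y,y')$ has zero classes modulo the kernel of the difference map $(G\times G')[p^\infty]\to P$. By (\ref{fn}), $\varphi-\varphi'$ is divisible by every $p^n$ in $P^0(E'[[\eta]])$, where $E'=(FCC')^{sep}$. It therefore vanishes. The coefficients of $\varphi$ thus lie in $(KC)^{alg}\cap(KC')^{alg}=K$, and Lemma \ref{arc} applies.

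\smallskip
{\em Case (I).} Now $\iota(E)\subset\cR_E$. After translation, $y$ lies in the subgroup $G^1$ generated by its locus over $F_s$. Let $Q$ be the image of $\wh{G^1}$ in $P$, and let $\varphi\in Q(\cR_E)$ be the image of the arc of $y$. For each $n$ there is an $E$-point $y_n$ with $y\in\rho_n(y_n)+G(F_s)$. By (\ref{fn}),
\begin{equation}\label{divisible}
\varphi\in\bigcap_np^nQ(\cR_E).
\end{equation}

\begin{claim}
$Q$ is isogenous over $F_s$ to a group over $k$.
\end{claim}
\begin{prclaim}
For this proof only, enlarge $C$ and replace $y$ by a sum of independent conjugates over $F_s$, so that $y$ is generic in $G^1$. Then (\ref{divisible}) still holds, and $\varphi$ is a dominant map to $Q$. We use only these two properties, and argue by induction on the number of slopes.

After an isogeny, the lowest slope quotient $Q_2=Q/Q_1$ is a group over $\Fp$ with $\Fr^a=p^b$, and there is a section $s:Q_2\to Q$ over $K$. Write $\varphi=\varphi_1+s(\varphi_2)$. Multiplication by $p$ is bijective on $Q(\cR_\Omega)$, so we may put
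$$\chi_n(\eta)=(p^{-bn}\varphi)(\eta^{p^{an}})\in Q(\cR_E).$$
The $Q_2$-component $\chi_{n,2}$ is obtained by raising the coefficients of $\varphi_2$ to the power $p^{-an}$. The $Q_1$-component is obtained in the same way from $\Fr^{an}p^{-bn}\varphi_1$. Its order of vanishing tends to infinity, because the slopes of $Q_1$ exceed $b/a$. Hence the coefficients of $s(\chi_{n,2})$ lie in $E$ up to an order which tends to infinity.

Let $\lambda:\Omega\to E$ be $E$-linear and zero on $E$, and apply it to the coefficients of the power series defining $s$. The order of $(\lambda s)(\chi_{n,2})$ tends to infinity. Since $\varphi_2$ is dominant, Chevalley's lemma gives for each $l$ an $l'$ such that a series $g$ has order at least $l$ whenever $g(\varphi_2)$ has order at least $l'$. As $\Omega$ is perfect, the same $l'$ works for every $\chi_{n,2}$. So $\lambda s=0$ for all $\lambda$, and $s$ is defined over $E\cap K=F_s$. Thus $Q=Q_1\times Q_2$ over $F_s$, and induction applies to $(Q_1,\varphi_1)$.
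\end{prclaim}

Compose with an isogeny to a group over $k$. As $p^n=\Ver^n\Fr^n$, (\ref{divisible}) shows that the coefficients of $\varphi$ lie in every $E^{p^n}$, hence in $C$. Lemma \ref{arc} applies again.
\end{proof}

\begin{corollary}\label{onescale}
In case (I) or (II), if $w\in G(L)$ is standard modulo $H$, there is $N$ such that the image of $w$ in $G/N$ is $E$-rational, $w$ descends modulo $N$, and
$$\dim N\le\dim H+\td(w/E).$$
\end{corollary}
\begin{proof}
Apply Theorem \ref{socle}, and then Proposition \ref{descent} to $G/G^1$ and $\bar H$.
\end{proof}

\section{Mordell-Lang and Zilber-Pink}

\subsection{Passing to the ultrapower}

Let $G,X,\Gamma,\Xi$ be as in Theorem \ref{main}. Choose $F$ over which $G$, $X$ and a maximal independent subset of $\Gamma$ are defined. Each $X\cap(\gamma+B)$, with $\gamma\in\Gamma$ and $B$ semiabelian, is defined over $F^{alg}$. So we may assume that $K=F^{alg}$.

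Write $\Xi=\{x_i:i\in I\}$, with $x_i\in\gamma_i+B_i$, $\gamma_i\in\Gamma$ and $\dim B_i\le d$. Choose $\cU$ containing $\{i:x_i\in O\}$ for every nonempty open $O\subset X$. Then $x=(x_i)\in X({}^*K)$ is generic over $K$.

\begin{proposition}\label{standard}
Let $\phi_j:G\to G_j$, $0\le j\le r$, be homomorphisms over $K$. Suppose that $G_0$ is defined over $F_s$ and that $G_j[p^\infty]$ descends to $k$ for $j\ge1$. Let each of $\sigma_1,\dots,\sigma_r$ be an infinite Frobenius, and suppose that the point
$$w=(\phi_0(x),\phi_1(x)^{\sigma_1},\dots,\phi_r(x)^{\sigma_r})$$
of $\tilde G=G_0\times G_1^{\sigma_1}\times\dots\times G_r^{\sigma_r}$ is $L$-rational. Then $w$ is standard modulo some $H$ of dimension at most $d$. If the $B_i$ are abelian varieties, $H$ can be taken inside an abelian subvariety of $\tilde G$.
\end{proposition}
\begin{proof}
The group $\tilde G$ is of mixed type; let $\cG$ be its $p$-divisible group over $F_s$. It is the ultraproduct of groups $\tilde G_i$ over $F_s$. The components $w_i$ of $w$ are the images of the $x_i$ under homomorphisms $G\to\tilde G_i$, built from the $\phi_j$ and powers of $\Fr$. Let $\tilde B_i$ be the image of $B_i$. The ultraproducts of the $\tilde B_i[p^n]$ form a $p$-divisible subgroup $H\subset\cG$ of dimension at most $d$, which satisfies the last assertion. By Fact \ref{rigid} it is defined over $F_s$. Put $P=\cG/H$.

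Let $g=\dim G$ and $e=2g+\dim\Gamma\otimes\Q$. Every finitely generated subgroup of $\Gamma$ has a set of $e$ generators. So for any indices $i_1,\dots,i_l$, the point $(\gamma_{i_1},\dots,\gamma_{i_l})$ lies in the image of a homomorphism $G^e\to G^l$. Hence $(w_{i_1},\dots,w_{i_l})$ lies in a semiabelian subvariety which contains $\prod_\nu\tilde B_{i_\nu}$ with codimension at most $eg$.

Let $L'$ be the ultrapower of $F_s$ by the product ultrafilter $\cU^{\otimes l}$. The $l$ embeddings $L\to L'$ give copies $w^{(1)},\dots,w^{(l)}$ of $w$. The subvarieties just found give a $p$-divisible subgroup $P'\subset P^l$ of height at most $2eg$, such that $(\kappa_n(w^{(\nu)}))_\nu$ comes from $H^1(L',P'[p^n])$ for all $n$.

The $\Z_p$-module $\Hom(P',P)$ is free, of rank bounded independently of $l$. For large $l$ the projections $P'\to P$ therefore satisfy a linear relation with coefficients $a_\nu\in\Z_p$, one of which is a unit. Thus $\sum a_\nu\kappa_n(w^{(\nu)})=0$.

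Represent $\kappa_n(w)$ by classes $\xi_i\in H^1(F_s,P[p^n])$. Then $\sum a_\nu\xi_{i_\nu}=0$ for almost all $i_1$, almost all $i_2$, and so on. Fixing $i_1,\dots,i_{l-1}$ shows that $a_l\xi_i$ is constant almost everywhere. By descending induction the same holds for each $a_\nu\xi_i$, hence for $\xi_i$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

{\em Part (b).} Here $x\in G(L)$. Apply Proposition \ref{standard} with $r=0$, and then Corollary \ref{onescale} in case (I). The image $\bar x$ of $x$ in $G/N$ is a translate of $\psi(z)$ by a $K$-point, with $z\in S_0(C)$. The locus of $z$ over $K$ is defined over $k$, so $X+N$ is special. As $\bar x$ is $E$-rational,
$$\dim(X+N)-\dim X=\dim N-\td(x/K(\bar x))\le\dim N-\td(x/E)\le d.$$

{\em Part (a).} We use induction on $\dim X$; points are special. By Lemma \ref{delta}(i), before choosing $F$ we may assume that $G[p^\infty]$ descends to $k$ over $K$. Let $m=(m_i)\in{}^*\mathbb N$ be least such that $w=x^\sigma$ is $L$-rational, where $\sigma(a)=a^{p^m}$. If $m$ is finite, then $p^mx\in G(L)$, and $\delta(X)=\delta(p^mX)\le d$ by (b).

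Suppose that $m$ is infinite, and put $C_1=C^{\sigma^{-1}}\supset K$. By minimality of $m$, $x$ is not $C_1$-rational. Apply Proposition \ref{standard} to $w\in G^\sigma(L)$, then Corollary \ref{onescale} in case (II), and transport the result by $\sigma^{-1}$. By Fact \ref{rigid}(i) we get $N\subset G$ and $\psi:S_0\to G/N$ over $K$, with $S_0$ over $k$, such that the image of $x$ in $G/N$ is
$$\bar x=\psi(z^{\sigma^{-1}})+x^*,\qquad z\in S_0^\sigma(K),\quad x^*\in(G/N)(C_1).$$
As before, $\dim(X+N)-\dim X\le\dim N-\td(w/E)\le d$. Let $\bar X$ and $X^*$ be the loci of $\bar x$ and $x^*$ over $K$. By Lemma \ref{delta}(ii), it remains to prove that $\delta(\bar X)\le d(\dim X-1)$.

The point $z^{\sigma^{-1}}$ is independent from $C_1$ over $k$. If $Z_0$ is its locus over $k$, we therefore have
$$\bar X=\psi(Z_0)+X^*.$$
The group $S_0$ is defined over a finite field $\Fq$, and almost all $m_i$ are congruent to a fixed integer $m_0$ modulo $[\Fq:\Fp]$. So almost all $z^{p^{-m_i}}$ are preimages of $z'=z^{p^{-m_0}}$ under powers of the Frobenius endomorphism $\pi$ of $S_0$. They lie in the division hull of $\Z[\pi]z'$, which has finite rank. Hence $X^*$ satisfies the hypothesis of the theorem, with the same $d$ and a larger $\Gamma$. If $\dim X^*<\dim X$, induction and Lemma \ref{delta}(iii) finish the proof.

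Otherwise $\dim X^*=\dim\bar X=\dim X$. Then $x$ is algebraic over $K(\bar x)$, so $\bar x$ is not $C_1$-rational, and $\psi(Z_0)$ is not a point. By dimensions, $\bar X=\zeta+X^*$ for every $\zeta\in\psi(Z_0)$. So $\bar X$ is stable under the nonzero subgroup $S$ generated by $\psi(Z_0)$. By induction, $\delta(\bar X)\le\delta(\bar X/S)\le d(\dim X-1)$.
\qed

\subsection{Proof of Theorem \ref{ZP}}

The preceding proof loses $d$ at each infinite level of inseparability. Under the hypothesis of Theorem \ref{ZP}, all levels can be treated at once.

\begin{proposition}\label{sharp}
Suppose that $G$ has no isotrivial subquotient of dimension at least $2$, that $X$ generates $G$, and that $X\cap(\Gamma+G_{[d]})$ is dense in $X$, with $\Gamma$ of finite rank. Then $\dim G\le\dim X+d$.
\end{proposition}
\begin{proof}
The toric part $T$ of $G$ and the isotrivial part of $G/T$ both have dimension at most $1$. If $T\ne0$ and almost all $B_i$ contain $T$, the assertion follows from that for $G/T$ and $d-1$. So we may assume that the $B_i$ are abelian varieties.

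\smallskip
{\em Separating the levels.} We define $0=N_0\subset N_1\subset\dots\subset N_r\subset G$ as follows. Given $N_{j-1}$, let $m_j\in{}^*\mathbb N$ be least such that $w_j=(x\bmod N_{j-1})^{\sigma_j}$ is $L$-rational, where $\sigma_j(a)=a^{p^{m_j}}$. If $m_j$ is infinite, define $N_j$ by requiring that the locus of $w_j$ over $C$ generate
$$J_j=(N_j/N_{j-1})^{\sigma_j}.$$
This group is nonzero by minimality of $m_j$. Since $(x\bmod N_j)^{\sigma_j}$ is $C$-rational, $m_j-m_{j+1}$ is infinite. We stop when $m_{r+1}$ is finite. Put $J_0=G/N_r$, and let $w_0\in J_0(L)$ be a $p$-power multiple of $x\bmod N_r$. Write $K_0=K$, and $K_j=C$ for $j\ge1$. Then
\begin{equation}\label{sum}
\dim X\ge\sum_{j=0}^r\td(w_j/K_j).
\end{equation}

For $j\ge1$, change $G/N_{j-1}$ by an isogeny so that its $p$-divisible group descends to $k$, and apply Proposition \ref{standard}. Then translate these $w_j$ into $J_j$ by $C$-points and apply Lemma \ref{restrict}. After multiplication by a power of $p$, the point $w=(w_j)$ of $J=\prod J_j$ is standard modulo some $H$, which has dimension at most $d$ and lies in an abelian subvariety of $J$.

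The $J_j$ are defined over pairwise linearly disjoint extensions of $k$. A composition factor common to two of them would thus be isotrivial. This is impossible, since $G$ has at most one toric factor and at most one isotrivial abelian factor. So every semiabelian subvariety of $J$ is a product of subvarieties of the $J_j$.

Theorem \ref{socle} now gives a quotient $\bar J=\prod\bar J_j$, in which the image $\bar w$ of $w$ is $E$-rational, and
\begin{equation}\label{count}
\dim G-\dim\bar J+\dim\bar H\le d+\td(w/E).
\end{equation}
The locus of $\bar w_j$ over $K_j$ generates $\bar J_j$.

\smallskip
{\em The algebraic quotient.} Divide $\bar J_j$ by its largest abelian subvariety. There $\bar H$ has image zero, so this quotient is isotrivial by Proposition \ref{descent}. It therefore has dimension at most $1$. It follows that $\bar J_j$ is isogenous to the product of a torus and an abelian variety. So it has an isotrivial subgroup $I_j$, of dimension at most $1$, such that $A_j=\bar J_j/I_j$ is an abelian variety without isotrivial factor.

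Proposition \ref{kernel} of the appendix, applied to $\prod A_j$, gives $\dim\bar H\ge\sum\dim A_j$. Also $\td(\bar w_j/K_j)\ge\dim I_j$, whence
$$\td(w_j/K_j)\ge\dim I_j+\td(w_j/E).$$
Combining these with (\ref{count}) and (\ref{sum}), we obtain
$$\dim G\le d+\td(w/E)+\sum\dim I_j\le d+\dim X.$$
\end{proof}

\begin{corollary}\label{pink}
Let $G$ be as in Proposition \ref{sharp}. If a subvariety $X$ has a dense set of points lying in algebraic subgroups of dimension at most $d$, then $X$ has defect at most $d$.
\end{corollary}
\begin{proof}
Translating by a torsion point and shrinking $G$, we may assume that $\langle X\rangle=G$. As above, we reduce to the case where the points $x_i$ lie in torsion translates of abelian subvarieties $B_i$.

Let $X$ generate $G^1$, and let $a$ be its image in $\bar G=G/G^1$. The point $a$ lies in no proper algebraic subgroup, so $B_i\to\bar G$ is onto. By Poincar\'e reducibility this map has a section up to isogeny. Hence $x_i\in\Gamma+(B_i\cap G^1)^0$, where $\Gamma$ is the division hull of $\Hom(\bar G,G)a$. Translate $X$ into $G^1$, enlarging $\Gamma$ accordingly. Proposition \ref{sharp} gives $\dim G^1\le\dim X+d-\dim\bar G$.
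\end{proof}

We can now prove Theorem \ref{ZP}. Let $G$ be as in Proposition \ref{sharp}, and suppose that $X$ has infinitely many optimal subvarieties $Y_i$. We may assume that $\dim Y_i=e$ and $\dim\langle Y_i\rangle=b$ for all $i$. Let $Z\subset X$ be a minimal closed set containing infinitely many $Y_i$. It is irreducible, these $Y_i$ are dense in it, and $\dim Z>e$.

Embed $G$ in a projective space, and let $\Lambda$ be a linear space of codimension $e$ which is generic over $K$. The incidence variety of pairs $(z,\Lambda)$ with $z\in Z\cap\Lambda$ is irreducible. Its parts above the $Y_i$ have dense union, and each dominates the Grassmannian. So the points of the $Y_i\cap\Lambda$ are dense in any component $Z'$ of $Z\cap\Lambda$. As $Z'$ contains a $K$-generic point of $Z$, we have $\langle Z'\rangle=\langle Z\rangle$. Corollary \ref{pink}, over an algebraically closed field of definition of $\Lambda$, gives
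$$\dim\langle Z\rangle-(\dim Z-e)\le b.$$
So the defect of $Z$ is at most that of $Y_i$, contradicting optimality.

Conversely, let $G_1/G_2$ be an isotrivial subquotient of dimension at least $2$. It contains the image of a curve over $k$ which is not a coset, and this image has infinitely many torsion points. Its preimage $X\subset G_1$ has positive defect and contains infinitely many torsion cosets of codimension one. All of them are optimal in $X$.
\qed

\section{Examples}

The bound in Theorem \ref{main}(b) is attained. Take nonzero abelian varieties $A,A'$ without isotrivial factor, with $\dim A'=d$, and a general complete intersection $X\subset A\times A'$ of codimension $d$. Then $X\to A$ is generically \'etale, so $X$ has a dense set of separable points above the prime-to-$p$ torsion of $A$. Special subvarieties of $A\times A'$ are cosets, so $\delta(X)=d$.

\begin{proposition}
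Suppose that $K\ne k$. For all $r\ge2$ and $d\ge1$, there is a subvariety $X$ of a torus, satisfying the hypothesis of Theorem \ref{main}, with $\dim X=2r-2$ and $\delta(X)=rd$.
\end{proposition}
\begin{proof}
Fix $t_0\in K\setminus k$, a power $q\ge2r+rd$ of $p$, and distinct $\beta_1,\dots,\beta_d\in\Fq$. Take variables $t_a$ for $0<|a|<r$. Let $X$ be parametrized by the two families of coordinates
$$u_{a,\alpha}=t_a-\alpha\quad(a\neq0,\ \alpha\in\Fq),\qquad
v_{i,j}=t_i+\dots+t_{i+r-1}-\beta_j\quad(-r<i\le0,\ 1\le j\le d).$$
For a power $Q$ of $q$, substitute $t_a=t_0^{Q^a}$. The resulting points are dense in $X$, since a nonzero polynomial over $k$ in $t_0$ and the $t_a$ stays nonzero for large $Q$. Their $u$-coordinates lie in the division hull of the group generated by the $t_0-\alpha$. Their $v$-coordinates lie in the $d$-dimensional torus $v_{i+1,j}=v_{i,j}^Q$. So the hypothesis holds.

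The projection of $X$ to the $u$-coordinates is defined over $k$, whence $\delta(X)\le rd$. Suppose that $X+N$ is special, of dimension less than $2r-2+rd$. Enlarging $N$ without changing $X+N$, we may assume that the image of $X$ modulo $N$ is a translate of a variety over $k$. Let $\Lambda$ be the group of characters trivial on $N$. There are then constants $c_\chi\in K^\times$ such that the functions $\chi/c_\chi$ on $X$, for $\chi\in\Lambda$, generate over $k$ a field $M$ linearly disjoint from $K$.

Since $\dim N\le q-2$, for each $a\ne0$ there are independent $\chi,\chi'\in\Lambda$ involving only the $u_{a,\alpha}$. The image of $X$ under $(\chi,\chi')$ is a curve over $k$ with finite stabilizer. Its translate by $(c_\chi,c_{\chi'})^{-1}$ is also defined over $k$. Hence $c_\chi\in k$, and $t_a$ is algebraic over $M$.

Comparing transcendence degrees, $M$ is algebraic over $k(t_a:a\neq0)$, and so is contained in that field. Now the $v_{i,j}$ are pairwise non-proportional polynomials of degree one in the variables $t_a$, and none is proportional to a polynomial over $k$. By unique factorization, no character in $\Lambda$ involves them. So $N$ contains the torus of the $v$-coordinates, and $\dim(X+N)\ge2r-2+rd$, a contradiction.
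\end{proof}

\section{Appendix: a theorem of the kernel}

\begin{proposition}\label{kernel}
Let $A=A_0\times A_1$ be an abelian variety of mixed type without isotrivial factor, with $A_0$ over $F_s$ and $A_1$ over $C$. Let $y=(y_0,y_1)\in A(E)$. Suppose that the locus of $y_0$ over $K$ generates $A_0$ and that the locus of $y_1$ over $C$ generates $A_1$. If $y$ is standard modulo $H$, then $\dim H=\dim A$.
\end{proposition}

We deduce this by specialization from the following lemma.

\begin{lemma}\label{global}
Let $A$ be an abelian variety over $F_s$, and let $y\in A(F_s)$ lie in no proper algebraic subgroup. If all the classes $\kappa_n(y)$ modulo $H\subset A[p^\infty]$ vanish over $F_s$, then $\dim H=\dim A$.
\end{lemma}

For the proof, descend $(A,y)$ to an abelian scheme with constant Newton polygon and a section, over a smooth geometrically connected variety $S$ over some $\Fq$. We choose $S$ so that its function field $F_0$ has separable closure $F_s$. The $1$-motive defined by $y$ has a $p$-divisible group
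$$0\to A[p^\infty]\to\cG\to\Q_p/\Z_p\to0.$$
Let $0\to M_A\to M\to{\bf 1}\to0$ be the duals of the contravariant Dieudonn\'e $F$-isocrystals, with fibres $V_A\subset V$ at the point ${\rm Spec}\,K$ of $S$. By a {\em translation} of $V$ we mean a linear automorphism which is the identity on $V_A$ and on $V/V_A$. We use the following published results.

\begin{fact}\label{isoc}
(i) Homomorphisms between generic fibres of $p$-divisible groups on $S$ extend to $S$, and $\End(A[p^\infty])=\End(A)\otimes\Z_p$ {\rm\cite[Corollary 1.2, Theorem 2.6]{dJ}}. The Dieudonn\'e functor on $S$ is fully faithful {\rm\cite{BM}}, as is the functor from overconvergent to convergent $F$-isocrystals {\rm\cite{Ke}}.

(ii) $M_A$ and $M$ come from overconvergent $F$-isocrystals $M_A^\dagger$ and $M^\dagger$, and $M_A^\dagger$ is semisimple {\rm\cite[Section 3, especially Corollary 3.3.3.1]{Am}}.

(iii) The monodromy group of the convergent isocrystal $M$ is the stabilizer of the slope filtration of $V$ in the monodromy group of the overconvergent isocrystal $M^\dagger$ {\rm\cite[Theorem 1.1.1]{DA}}.

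(iv) Unit-root $F$-isocrystals on $S$ are equivalent to continuous $\Q_p$-representations of $\pi_1(S)$ {\rm\cite{Cr}}.
\end{fact}

\noindent{\it Proof of Lemma \ref{global}.} We first show that the monodromy group of $M$ contains all translations.

The isocrystal underlying $M_A^\dagger$ is semisimple. So it has a smallest subobject $R$ such that the extension $M^\dagger/R$ splits, and $R$ is stable under Frobenius. By the Weil bounds, the $q$-Frobenius has no eigenvalue $1$ on $H^0(M^\dagger_A/R)$. There is thus a unique splitting fixed by it, and $M^\dagger/R$ splits as an $F$-isocrystal.

If $R\ne M_A^\dagger$, then by (i) and (ii) some nonzero element of $\End(A)\otimes\Q_p$ kills the Kummer class of $y$ over $F_0$. But $\End(A)\to A(F_0)$, $\phi\mapsto\phi(y)$, is injective. The Kummer map is injective on $A(F_0)\otimes\Q_p$, since $A(F_0)$ is finitely generated. Hence $R=M_A^\dagger$.

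The monodromy group of $M_A^\dagger$ is reductive. So $V$ splits, as a representation of the monodromy group of $M^\dagger$, modulo the subspace of $V_A$ formed by the translations in that group. This subspace must therefore be $V_A$. Translations preserve the slope filtration, whose proper steps lie in $V_A$. By (iii), they all lie in the monodromy group of $M$.

\smallskip
Suppose now that $\dim H<\dim A$. There is then a simple formal group $D$ over $\Fp$ and a nonzero $f:\wh A\to D$ over $F_s$ which kills $H^0$. Put $U=\Hom_{F_s}(\wh A,D)\otimes\Q$. Let $T_A\subset T$ be the rational Tate modules of the \'etale quotients of $A[p^\infty]$ and $\cG$. Pushing out and pulling back the connected-\'etale sequence of $\cG$ gives a Galois-equivariant $\Q_p$-linear map
$$U\otimes T\longrightarrow\Ext^1_{F_s}(\Q_p/\Z_p,D)\otimes\Q.$$
Let $\mathcal K$ be its kernel. By hypothesis $\cG/H\to\Q_p/\Z_p$ splits over $F_s$, so $f\otimes v\in\mathcal K$ for some $v\in T\setminus T_A$.

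Let $M_D$ be the constant $F$-isocrystal of $D$, and let $M_\lambda$ be the graded piece of $M$ of the same slope. Then $U$ is a subrepresentation of $\Hom_K(\wh A,D)\otimes\Q$, which corresponds under (iv) to the internal $\Hom(M_\lambda,M_D)$. Likewise $T$ corresponds to the unit-root quotient $M_0$ of $M$. So $\mathcal K$ spans the fibre of a subobject of $\Hom(M_\lambda,M_D)\otimes M_0$, and this fibre is stable under translations. Translations act trivially on the first factor, and add arbitrary elements of $T_A$ to $v$. Hence $f\otimes T\subset\mathcal K$. This means that a multiple of $f$ extends to $\cG\to D$ over $F_s$.

Thus $U_0=\Hom_{F_s}(\cG,D)$ is a nonzero Galois-stable $\Z_p$-submodule of $U$, of finite rank and unramified on $S$. The evaluation map $\cG\to\Hom(U_0,D)$ descends to $F_0$, and its target is the generic fibre of a connected $p$-divisible group on $S$. By (i) it extends to $S$. Its kernel gives a proper subobject of $M$ which maps onto ${\bf 1}$. The fibre of such a subobject cannot be stable under all translations, a contradiction.
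\qed

\noindent{\it Proof of Proposition \ref{kernel}.} {\em Reduction to vanishing classes.} Take an independent copy $C'$ of $C$ and the conjugate $(A',y')$ over $K$, as in case (II) of Proposition \ref{descent}. The point $(y,y')$ has zero Kummer classes modulo the kernel of the difference map $(A\times A')[p^\infty]\to P$.

The locus of $(y_0,y_0')$ over $K$ is a product, so it generates $A_0^2$. The locus of $(y_1,y_1')$ over $(CC')^{alg}$ generates $A_1\times A_1'$, because $A_1$ and $A_1'$ have no common isogeny factor. Changing notation, we may assume that $\kappa_n(y)=0$ for all $n$.

\smallskip
{\em Choice of a specialization.} Fix a prime $\ell\neq p$. After a finite separable extension of $F$, suppose that $A_0$, its endomorphisms and its $\ell$-torsion are defined over $F=k(S)$, with $S$ smooth. Let $y$ be rational over a finite separable extension $F'$ of $FC$. By the Lang-N\'eron theorem, $\Delta=A_0(F')$ is finitely generated.

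Spread everything out over a normal $k$-variety $B$ with $k(B)\subset C$. Thus $A_1$ becomes an abelian scheme over $B$ with constant Newton polygon. The field $F'$ is the function field of the $C$-fibre of a scheme $S'$, \'etale over $S\times B$, whose fibres over $B$ are geometrically integral. The point $y$ and the elements of $\Delta$ become sections over $S'$. For $b\in B(k)$ we get a point $y_b$ of $A_0\times A_{1,b}$ over $k(S'_b)$.

For $b$ in a dense open set, $y_b$ lies in no proper algebraic subgroup. Since $A_0$ has no isotrivial factor, it is enough to check this in each of the two factors. That $S'_b\to A_{1,b}$ has generating image holds on a dense open set.

For $A_0$ we use N\'eron's specialization argument \cite[11.1]{Se}. For a representative $\xi$ of each nonzero class of $\Delta/\ell\Delta$, the \'etale cover $[\ell]^{-1}\xi$ has no section over $F'$. It thus has none over $k(S'_b)$ for general $b$. So specialization is injective modulo $\ell$, and we may assume that it is injective on the finite torsion subgroup of $\Delta$. As $A_0[\ell]\subset\Delta$, its kernel is $\ell$-divisible, torsion-free and finitely generated, hence zero. In particular no nonzero endomorphism kills $y_{0,b}$.

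\smallskip
{\em Specializing $H$.} Fix such a $b$, and choose a valuation ring $\cO$ of $C$, centred at $b$, with residue field $k$. By \cite[Corollary 3.2]{OZ}, a $p$-divisible group with constant Newton polygon on $B$ becomes isogenous to a constant one over the perfection of the universal pro-\'etale cover of $B$. This therefore also holds over $\cO$. After an isogeny over $\cO$, we may assume that $A_1[p^\infty]$ comes from a group $\cG_1$ over $k$. By Fact \ref{rigid}(iii), $H$ is a subgroup of $A_0[p^\infty]\times\cG_1$ defined over $F_s$.

Let $\cO'\subset E$ be the strict henselization of the local ring of $S'\times_B\cO$ at the generic point of its special fibre. It is a normal domain containing $F_s$, with residue field $F_s$. The $P[p^n]$-torsor of $y$ is finite over $\cO'$ and has an $E$-point. Its \'etale quotient is split over $\cO'$, so this point is purely inseparable over the fraction field of $\cO'$. It is also separable, hence rational, hence an $\cO'$-point. Reducing it, we get $\kappa_n(y_b)=0$ over $F_s$ for all $n$. Lemma \ref{global} gives $\dim H=\dim A$.
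\qed

\end{document}
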